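\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\bi}{\mathbf i}
\newcommand{\bV}{\mathbf V}
\newcommand{\bG}{\mathbf G}
\newcommand{\bE}{\mathbf E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\HC}{\mathcal{HC}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fr}{\mathfrak r}
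\newcommand{\fu}{\mathfrak u}
\newcommand{\sa}{\mathsf a}
\newcommand{\Pol}{\mathsf{Pol}}
\newcommand{\nil}{\text{-}\mathrm{mod}_{\mathrm{nil}}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Par}{Par}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}

\title{On Harish-Chandra modules over real unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Lefschetz principle predicts that representations of real reductive groups have counterparts over $p$-adic fields. We establish it for $U(p,q)$ at the level of categories. For every infinitesimal character, we prove that the Etingof--Freund--Ma functor identifies Harish-Chandra modules with nilpotent modules over a one-sided quotient of an orientifold KLRW algebra. This gives explicit graded presentations of all blocks. The functor matches Langlands parameters, and it preserves and reflects unitarity. For real infinitesimal character, its image is a Serre subcategory of the smooth representations of a $p$-adic odd orthogonal group.
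\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Gelfand \cite{Gel71} described the principal block of Harish-Chandra modules for $SL_2(\mathbb R)$ by a quiver with relations, and proposed to look for such descriptions for all semisimple groups; see \cite{BG26} for a recent treatment of his example. Their existence was shown by Bernstein--Gelfand--Gelfand \cite{BGG78}. Apart from complex groups, explicit answers are known in few cases, such as Khoroshkin's for $SU(n,1)$ \cite{Kho80}. For quasi-split groups at regular integral infinitesimal character, Bezrukavnikov--Vilonen \cite{BV21} identified the controlling algebra with a geometric Ext algebra, without giving generators and relations.

A second circle of questions goes under the name of Harish-Chandra's Lefschetz principle. For general linear groups it is realized by functors to graded Hecke algebras, constructed by Arakawa--Suzuki \cite{AS98}, Ciubotaru--Trapa \cite{CT12} and Chan--Wong \cite{CW}. Fujita \cite{Fuj18} proved that the first of these is fully faithful on blocks of a deformed category $\mathcal O$. Outside type A, Barbasch \cite{Bar10} matched the real and $p$-adic spherical unitary duals of split classical groups, and Ciubotaru \cite{Ciu26} recently treated generic spherical representations of all Chevalley groups.

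For $U(p,q)$, Etingof--Freund--Ma \cite{EFM09} defined functors to graded Hecke algebras of type B. Their values on principal series were studied in \cite{Ma}. Ciubotaru--Trapa \cite{CT11} proved that one of them sends irreducible spherical modules to irreducible modules and preserves their unitarity. More recently, Barchini--Trapa \cite{BT} compared real and $p$-adic Kazhdan--Lusztig polynomials, and Deng--Huang--Xu--Zhao \cite{DHXZ26} matched Langlands parameters and Arthur packets of real unitary groups with those of $p$-adic symplectic and orthogonal groups. To our knowledge it has remained open whether such comparisons come from an equivalence of categories, and whether they match the full unitary duals.

The purpose of this paper is to settle both problems for $U(p,q)$. The passage from Hecke algebras to diagram algebras (Proposition~\ref{prop:KLR}) follows the work of Shen--Song--Xiong \cite{SSX26} on truncated shifted iYangians, which builds on \cite{KTWWY19}. They place the algebra of interest in a corner of a diagram algebra with mirrors and pass through a Morita equivalence. They then compare completed polynomial representations on generalized weight spaces, and arrive at an orientifold KLRW (oKLRW) algebra whose red strands record the parameters. In our setting the mirror is the Cartan involution, and the position of a single red strand records $p-q$.

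\subsection{Main results}\label{sec:main}
Let $V=V_+\oplus V_-$ with $\dim V_+=p$, $\dim V_-=q$ and $n=p+q\geq1$. Put $\fg=\mathfrak{gl}(V)$ and $K=GL(V_+)\times GL(V_-)$. For $\Lambda\in\C^n/S_n$, let $\HC_\Lambda(p,q)$ be the category of finite length $(\fg,K)$-modules with generalized infinitesimal character $\Lambda$. The trivial module has $\Lambda=\rho=(\frac{n-1}2,\dots,\frac{1-n}2)$. We assume that $\HC_\Lambda(p,q)\neq0$ for at least one signature with $p+q=n$.

Choose an integer $N$ such that
\begin{equation}\label{eq:z}
z_i:=\Lambda_i-N-\tfrac n2\quad\text{satisfies}\quad \Re z_i<-1\qquad(1\le i\le n),
\end{equation}
and set
\begin{equation}\label{eq:data}
c=q-p-\tfrac12,\qquad k=|c|-\tfrac12,\qquad D=\sum_i(\tfrac12-z_i),\qquad d=D-\tbinom{k+1}2 .
\end{equation}
The map $(p,q)\mapsto k$ is a bijection from the signatures with $p+q=n$ onto $\{0,\dots,n\}$. For $a\in\C$ we use the formal expression $\langle a\rangle=(t^a-t^{1-a})/(1-t)$. Let $\beta$ be the set of words $\bi=(i_1,\dots,i_d)\in\C^d$ with
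\begin{equation}\label{eq:beta}
\sum_{j=1}^d(t^{i_j}+t^{-i_j})=\sum_{i=1}^n\langle z_i\rangle-\sum_{j=1}^k\langle\tfrac12-j\rangle .
\end{equation}
It is either empty or one orbit of the group of signed permutations. We consider the Etingof--Freund--Ma functor
\begin{equation}\label{eq:F}
F(M)=\Hom_K(\xi,M\otimes V^{\otimes d}),\qquad \xi=(\det V_+)^{q+N}\otimes(\det V_-)^{p+N+1}.
\end{equation}
It takes values in modules over the graded Hecke algebra $\HH_d(c)$ of type B. The one-sided oKLRW algebra $\overline{\cR}{}^c_\beta$ is introduced in Definition~\ref{def:R}.

\begin{theorem}[Theorems \ref{thm:equiv}, \ref{thm:param} and \ref{thm:unitary}]\label{thm:main}
\leavevmode
\begin{enumerate}
\item The functor $F$ is an equivalence from $\HC_\Lambda(p,q)$ onto the category of finite-dimensional $\HH_d(c)$-modules all of whose weights $\bi$ lie in $\beta$ and satisfy $\Re i_1<0$. Consequently,
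\[
\HC_\Lambda(p,q)\cong\overline{\cR}{}^c_\beta\nil .
\]
\item The functors for all signatures together map the packet with Langlands parameter $\zeta\mapsto\bigoplus_i\zeta^{\Lambda_i}\bar\zeta^{-\Lambda_{w(i)}}$ bijectively onto the simple modules with multisegment $\sum_i[z_i,-z_{w(i)}]$.
\item If $N+\frac n2>1+\|\Re\Lambda\|$, then an irreducible module $L$ is unitary if and only if $F(L)$ is unitary.
\end{enumerate}
\end{theorem}

No regularity, integrality or quasi-splitness is assumed. For real $\Lambda$ we deduce in Corollary~\ref{cor:padic} that $\bigoplus_{p+q=n}\HC_\Lambda(p,q)$ is a Serre subcategory of the smooth representations of the two $p$-adic forms of $SO_{2D+1}$, with the same unitary irreducibles.

The main algebraic step is Theorem~\ref{thm:corner}. It identifies the endomorphism algebra of a projective $(\fg,K)$-module with a corner in the quotient of $\HH_d(c)$ by two antisymmetrizers. We then show that the idempotent defining this corner kills no simple $\overline{\cR}{}^c_\beta$-module. For this we bound the number of simple modules using Lusztig's cuspidal local systems (Proposition~\ref{prop:admissible}) and compare with the Langlands classification.

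\subsection{Further directions}
Three questions are not treated here. First, Theorem~\ref{thm:main}(2) labels each packet by the characters of its component group. We have not compared this labeling with the Whittaker-normalized one.

Second, $F$ preserves $\Ext^1$ because its image is closed under extensions. We expect the same in all degrees.

Third, for real orthogonal and symplectic groups the vector representation is self-dual. An analogue of Theorem~\ref{thm:corner} would need cups and caps in addition to the mirror.

\section{One-sided oKLRW algebras}
In this section, we recall graded Hecke algebras of type B and their oKLRW form. We then define the one-sided quotients and restrict the possible parameters of their simple modules.

\subsection{Graded Hecke algebras}
Let $W_d$ be the group of signed permutations of the coordinates of $\C^d$. Write $s_j=(j\ j+1)$ for $j<d$, let $\gamma_j$ be the $j$th sign change, and put $s_d=\gamma_d$. Fix $c\in\C^\times$ and set
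\[
\alpha_j(x)=x_{j+1}-x_j,\quad c_j=1\quad(j<d),\qquad \alpha_d(x)=x_d,\quad c_d=c .
\]
The algebra $\HH_d(c)$ is $\C[x_1,\dots,x_d]\otimes\C W_d$, with both factors as subalgebras and
\begin{equation}\label{eq:hecke}
s_jf-f^{s_j}s_j=c_j\,\frac{f-f^{s_j}}{\alpha_j(x)}\qquad(f\in\C[x],\ 1\le j\le d).
\end{equation}
A \emph{weight} of a module is a joint eigenvalue of $(x_1,\dots,x_d)$. The algebra is generated by $W_d$ and
\begin{equation}\label{eq:xtilde}
\tilde x=x_d-c\gamma_d-\tfrac12\sum_{j<d}(j\ d)(1-\gamma_j\gamma_d).
\end{equation}
Unitarity refers to the conjugate-linear anti-involution that comes from $p$-adic groups \cite{BM93,CT11}. It is given by $w^*=w^{-1}$ and $\tilde x^*=-\tilde x$. We identify $\HH_d(c)$ with $\HH_d(-c)$ by $s_d\mapsto-s_d$, which respects weights and $*$.

\subsection{oKLRW algebras}
Let $\beta\subset\C^d$ be a $W_d$-orbit, and put $\Pol=\bigoplus_{\bi\in\beta}\C[y_1,\dots,y_d]e(\bi)$.

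\begin{definition}\label{def:R}
Let $\cR^c_\beta\subset\End(\Pol)$ be generated by the projections $e(\bi)$, the multiplications by the $y_j$ (dots), and the operators
\[
\psi_j\bigl(fe(\bi)\bigr)=
\begin{cases}
\alpha_j(y)^{-1}(f^{s_j}-f)\,e(\bi),&\alpha_j(\bi)=0,\\
\alpha_j(y)f^{s_j}\,e(s_j\bi),&\alpha_j(\bi)=-c_j,\\
f^{s_j}\,e(s_j\bi),&\text{otherwise},
\end{cases}
\qquad 1\le j\le d .
\]
The one-sided oKLRW algebra $\overline{\cR}{}^c_\beta$ is its quotient by the ideal generated by the $e(\bi)$ with $\Re i_1\geq0$. For $\beta=\emptyset$ both algebras are zero.
\end{definition}

The generators are homogeneous, so these algebras are graded. We write $\overline{\cR}{}^c_\beta\nil$ for the category of finite-dimensional modules on which the dots are nilpotent.

Diagrammatically, $\psi_j$ is a crossing for $j<d$, and $\psi_d$ reflects the last strand in a mirror on the right. The quiver has vertex set $\C$, arrows $i\to i-1$ and involution $i\mapsto-i$. Suppose that the letter $0$ does not occur in $\beta$, as is the case in \eqref{eq:beta} when $\Lambda\in\rho+\Z^n$. Reversing words and substituting $y_j\mapsto-y_{d+1-j}$ gives the polynomial representation of \cite[Prop.~2.8]{SSX26} with framing $\varpi_{-c}$. This framing can be drawn as one red strand next to the mirror \cite[Thm.~2.9]{SSX26}.

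That representation is faithful \cite[Cor.~2.16]{SSX26}, so $\cR^c_\beta$ has the following presentation. The $e(\bi)$ and $y_j$ multiply as in $\Pol$. We have $\psi_je(\bi)=e(s_j\bi)\psi_j$, and $\psi_j\psi_l=\psi_l\psi_j$ for $|j-l|>1$. After multiplying by $e(\bi)$ on the right,
\begin{align*}
\psi_jf-f^{s_j}\psi_j&=\delta_{\alpha_j(\bi),0}\,(f^{s_j}-f)/\alpha_j(y)\qquad(f\in\C[y]),\\
\psi_j^2&=\begin{cases}0,&\alpha_j(\bi)=0,\\ \pm\alpha_j(y),&\alpha_j(\bi)=\pm c_j,\\ 1,&\text{otherwise},\end{cases}\\
\psi_j\psi_{j+1}\psi_j-\psi_{j+1}\psi_j\psi_{j+1}&=\begin{cases}\pm1,&i_j=i_{j+2}=i_{j+1}\pm1,\\0,&\text{otherwise},\end{cases}\qquad(j\le d-2),\\
(\psi_{d-1}\psi_d)^2-(\psi_d\psi_{d-1})^2&=\begin{cases}\pm\psi_{d-1},&i_d=-i_{d-1}=\pm c,\\0,&\text{otherwise}.\end{cases}
\end{align*}
For the relations at the fixed vertex $0$, see \cite{Prz23}. Our proofs use only Definition~\ref{def:R}.

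The next statement is the degenerate form of an isomorphism of Varagnolo--Vasserot \cite{VV11}, whose type A prototype is in \cite{BK09,Rou}. We argue as in \cite[Sect.~4.4]{SSX26}.

\begin{prop}\label{prop:KLR}
The category $\overline{\cR}{}^c_\beta\nil$ is equivalent to the category of finite-dimensional $\HH_d(c)$-modules all of whose weights $\bi$ lie in $\beta$ and satisfy $\Re i_1<0$.
\end{prop}

\begin{proof}
The algebra $\HH_d(c)$ acts faithfully on $\C[x]$, with $s_j\cdot f=f^{s_j}+c_j(f-f^{s_j})/\alpha_j(x)$. It is finite over its central subalgebra $\C[x]^{W_d}$, and $\cR^c_\beta$ is finite over its central subalgebra $\Pol^{W_d}$. Complete the first at $\beta$ and the second at the graded maximal ideal. Since completion is exact, both completions act faithfully on $\widehat\Pol=\bigoplus_\bi\C[[y]]e(\bi)$, where $x_je(\bi)=(i_j+y_j)e(\bi)$. Both contain the multiplications by $\widehat\Pol$.

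If $\alpha_j(\bi)=0$, then $(s_j-1)e(\bi)=(\alpha_j(x)-c_j)\psi_je(\bi)$, and the first factor is a unit there. Otherwise $e(\bi)s_je(\bi)=c_j\alpha_j(x)^{-1}e(\bi)$, and the remaining component of $s_je(\bi)$ is
\[
fe(\bi)\longmapsto\frac{\alpha_j(x)-c_j}{\alpha_j(x)}\,f^{s_j}e(s_j\bi).
\]
The numerator equals $\alpha_j(y)$ if $\alpha_j(\bi)=-c_j$, and is a unit otherwise. So this component is a unit times $\psi_je(\bi)$. Hence the two completions coincide, and $e(\bi)$ is the projection onto the generalized weight space of weight $\bi$. The proposition follows.
\end{proof}

\subsection{Simple modules}\label{sec:simple}
Let $\bV=\bigoplus_{j\in\C}\bV_j$ be a finite-dimensional symplectic space whose form pairs $\bV_j$ with $\bV_{-j}$. Let $\bG\subset Sp(\bV)$ be the subgroup preserving the grading, and let $\bE$ be the degree $-1$ part of $\mathfrak{sp}(\bV)$.

Each $y\in\bE$ is a sum of graded Jordan blocks, and the degrees of a block form a \emph{segment} $[a,b]=(a,a+1,\dots,b)$. This identifies the $\bG$-orbits $\cO_\phi\subset\bE$ with the multisets $\phi$ of segments that have total character $\ch\bV=\sum_j\dim\bV_j\,t^j$, are stable under $[a,b]\mapsto[-b,-a]$, and contain each $[a,-a]$ with $a\in\Z$ an even number of times. The orbit $\cO_\phi$ carries $2^{m(\phi)}$ irreducible equivariant local systems, where $m(\phi)$ is the number of distinct segments $[a,-a]\in\phi$ with $a\in\frac12+\Z$. The symmetry of $\phi$ gives
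\begin{equation}\label{eq:starts}
\ch\bV=\sum_{[a,b]\in\phi}\langle a\rangle .
\end{equation}

For $k\geq0$, let $\beta_k$ be the set of words $\bi$ with
\[
\sum_j(t^{i_j}+t^{-i_j})=\ch\bV-\sum_{j=1}^k\langle\tfrac12-j\rangle .
\]
Let $\bi\in\beta_k$ have length $d$. Consider the variety of pairs consisting of $y\in\bE$ and a $y$-stable graded isotropic flag $0=\mathbf W_0\subset\dots\subset\mathbf W_d$, such that $\mathbf W_j/\mathbf W_{j-1}$ is a line of degree $i_j$ and $y$ has Jordan type $(2,4,\dots,2k)$ on $\mathbf W_d^\perp/\mathbf W_d$. Pull back to this variety the cuspidal local system on that nilpotent orbit. Let $\cK_\bi$ be its direct image with proper supports on $\bE$.

\begin{theorem}[Lusztig]\label{thm:lusztig}
\leavevmode
\begin{enumerate}
\item The complexes $\cK_\bi$ are semisimple. For each simple $\bG$-equivariant perverse sheaf $\cF$ on $\bE$, there is exactly one $k$ such that a shift of $\cF$ is a summand of $\bigoplus_{\bi\in\beta_k}\cK_\bi$.
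\item The multiplicity space $S(\cF)$ of $\cF$ in this sum is a simple $\HH_d(k+\frac12)$-module. Its generalized weight space of weight $\bi$ is the multiplicity space of $\cF$ in $\cK_\bi$. Each simple module with weights in $\beta_k$ arises in this way from exactly one $\cF$.
\end{enumerate}
\end{theorem}

This is contained in \cite[Sect.~8]{Lus95a} and \cite{Lus95b}; see also \cite{Sol}. The parameters are listed in \cite[2.13]{Lus88}. We normalize signs so that $x_j$ acts by the equivariant Chern class of $\mathbf W_j/\mathbf W_{j-1}$. Part (1) also holds for a graded general linear group, with complete flags and constant sheaves.

We denote by $\cS_k$ the category of finite-dimensional $\HH_d(k+\frac12)$-modules all of whose weights $\bi$ lie in $\beta_k$ and satisfy $\Re i_1<0$.

Say that $[a',b']$ \emph{lies below} $[a,b]$ if $a-a'$ and $b-b'$ are positive integers. Given $y\in\bE$, let $\bV=\bigoplus_{r=-s}^sM_r$ be a decomposition into graded $y$-stable subspaces such that the form pairs $M_r$ with $M_{-r}$. Let $\fr\subset\mathfrak{sp}(\bV)$ be the stabilizer of the flag $M_s\subset M_s\oplus M_{s-1}\subset\cdots$, and let $\fu$ be its nilradical. Subscripts on these Lie algebras indicate degrees.

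\begin{lemma}\label{lem:ext}
Suppose that no segment of $M_{r'}$ lies below a segment of $M_r$ for $r'>r$. Then $[y,\fu_0]=\fu_{-1}$. If the same holds for $r'=r$ as well, then $[y,\fr_0]=\fr_{-1}$.
\end{lemma}

\begin{proof}
The cokernel of $\operatorname{ad}y\colon\Hom(M_r,M_{r'})_0\to\Hom(M_r,M_{r'})_{-1}$ is $\Ext^1(M_r,M_{r'})$ in the category of graded $\C[y]$-modules. For two Jordan blocks this group vanishes unless the second segment lies below the first. This proves the assertions in $\mathfrak{gl}(\bV)$. Now take fixed points of the involution defining $\mathfrak{sp}(\bV)$.
\end{proof}

The following proposition uses a canonical parabolic subgroup attached to $y$, in the spirit of \cite{Lus95b}.

\begin{prop}\label{prop:admissible}
Let $\cF=\IC(\cO_\phi,\mathcal L)$. If $S(\cF)$ belongs to $\cS_k$, then $\Re a\le0$ for every $[a,b]\in\phi$.
\end{prop}

\begin{proof}
Suppose not, and take $y\in\cO_\phi$. Write $\bV=M_1\oplus M_0\oplus M_{-1}$, where $M_1\neq0$ is the sum of the blocks with $\Re a>0$, and $M_{-1}$ is the sum of those with $\Re b<0$. The first hypothesis of Lemma~\ref{lem:ext} holds.

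Let $\mathbf R=\mathbf L\mathbf U$ be the stabilizer of $M_1$ in $\bG$, with the Levi factor given by this decomposition. On $M_0\oplus M_{-1}$ the map $y$ is injective in all degrees of positive real part. Hence $M_1$ is the largest graded $y$-stable subspace concentrated in such degrees, and so $\bG_y\subset\mathbf R$. It follows that $\bG_y=\mathbf L_y\mathbf U_y$ has the same component group as $\mathbf L_y$. Thus $\mathcal L$ corresponds to a local system $\mathcal L'$ on $\cO'=\mathbf Ly$.

The orbit $\mathbf Uy$ is open in $y+\fu_{-1}$ by Lemma~\ref{lem:ext}, and it is closed because $\mathbf U$ is unipotent. Therefore $\mathbf Ry=\cO'+\fu_{-1}$. So the source of the proper map
\[
\bG\times_{\mathbf R}(\overline{\cO'}+\fu_{-1})\longrightarrow\bE
\]
has a dense orbit which maps isomorphically onto $\cO_\phi$. Its complement has smaller dimension, so the image of the complement misses $\cO_\phi$. By the decomposition theorem, $\cF$ is a summand, up to shift, of the complex induced from $\IC(\cO',\mathcal L')$.

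Apply Theorem~\ref{thm:lusztig}(1) to $GL(M_1)$ and $Sp(M_0)$. By transitivity of induction, $\cF$ occurs in some $\cK_\bi$ where $\bi$ begins with the degrees of $M_1$ in some order. By Theorem~\ref{thm:lusztig}, $\bi$ is a weight of $S(\cF)$. This is a contradiction, since $\Re i_1>0$.
\end{proof}

\section{Hecke algebras of $K$-types}
In this section, $N\in\Z$ and $d\geq0$ are arbitrary, $c=q-p-\frac12$, and $F$ is the functor \eqref{eq:F} on all $(\fg,K)$-modules. We describe a corner of its endomorphism algebra by generators and relations.

\subsection{The Etingof--Freund--Ma functor}
Let $J$ act on $V_\pm$ by $\pm1$, and let $\fg=\fk\oplus\fp$ be the corresponding Cartan decomposition. Write $\Omega=\sum E_{ab}\otimes E_{ba}=\Omega^\fk+\Omega^\fp$. We number the factors of $M\otimes V^{\otimes d}$ by $0,\dots,d$, and regard $F(M)$ as its $\xi$-isotypic subspace.

\begin{lemma}[\cite{EFM09}]\label{lem:EFM}
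The algebra $\HH_d(c)$ acts on $F(M)$, with $S_d$ permuting the copies of $V$, with $\gamma_j$ acting by $J$ on the $j$th copy, and with
\[
x_j=\sum_{0\le i<j}\Omega_{ij}-N-\tfrac12 .
\]
The element $\tilde x$ acts by $\Omega^\fp_{0d}$.
\end{lemma}

\begin{proof}
The type A relations are those of \cite{AS98}, and $\gamma_d$ commutes with $x_j$ for $j<d$. On $\xi$-isotypic vectors,
\[
\sum_{i<d}\Omega^\fk_{id}=\sum_{E_{ab}\in\fk}E_{ba}^{(d)}\bigl(\xi(E_{ab})-E_{ab}^{(d)}\bigr)=N+\tfrac12+c\gamma_d .
\]
Hence $x_d=c\gamma_d+\sum_{i<d}\Omega^\fp_{id}$. The last sum anticommutes with $\gamma_d$, which gives \eqref{eq:hecke} for $j=d$. The final assertion follows from $\Omega^\fp_{id}=\frac12(i\ d)(1-\gamma_i\gamma_d)$ for $i\geq1$.
\end{proof}

The functor $F$ is represented by the projective module $U(\fg)\otimes_{U(\fk)}(\xi\otimes(V^*)^{\otimes d})$. Let $B$ be the endomorphism algebra of $F$. For $m\geq 0$, let $C_m$ be the algebra of $K$-equivariant polynomial maps $\fp\to\End(V^{\otimes m})$. The PBW filtration and the trace form give $\operatorname{gr}B=C_d$.

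Lemma~\ref{lem:EFM} defines a filtered homomorphism $\Phi\colon\HH_d(c)\to B$, where $\deg x_j=1$. The symbol of $\Phi(x_j)$ sends $X\in\fp$ to $X$ acting on the $j$th factor.

Let $\sa_h$ be the antisymmetrizing idempotent on the first $h$ strands, and put $\sa_h^\pm=\sa_h\prod_{j\le h}\frac12(1\pm\gamma_j)$. These elements are taken to be zero if there are fewer than $h$ strands. The map $\Phi$ factors through
\[
\overline\HH=\HH_d(c)/(\sa^+_{p+1},\sa^-_{q+1}).
\]

\begin{theorem}\label{thm:corner}
For $d\geq n$, the map $\Phi$ induces an isomorphism $\sa_n\overline\HH\sa_n\cong\sa_nB\sa_n$.
\end{theorem}

The role of $\sa_n$ is to supply traces: the dots on $n$ antisymmetrized strands produce the invariants $\tr X^{2l}$, and they satisfy all trace identities.

\subsection{Trace identities}
Put $A_m=\C[x_1,\dots,x_m]\rtimes W_m=A_1^{\otimes m}\rtimes S_m$, so that $\operatorname{gr}\HH_d(c)=A_d$. We draw elements of $A_m$ as permutation diagrams whose strands carry elements of $A_1$, which slide freely along the strands. In $A_1$ we write $1_\pm=\frac12(1\pm\gamma)$, so $x1_\pm=1_\mp x$.

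Let $\overline A_m=A_m/(\sa^+_{p+1},\sa^-_{q+1})$. Schur--Weyl duality for $GL(V_+)$ and $GL(V_-)$ says that
\begin{equation}\label{eq:SW}
\text{the degree $0$ part of $\overline A_m$ is $\End_K(V^{\otimes m})$.}
\end{equation}

Let $\C[T]=\C[T_1,T_2,\dots]$ with $\deg T_l=2l$. Define a linear map $\tr\colon A_1\to\C[T]$ by
\[
\tr1_+=p,\quad\tr1_-=q,\quad\tr(x^{2l}1_\pm)=T_l,\quad\tr(x^{2l-1}1_\pm)=0\qquad(l\geq1).
\]
It vanishes on commutators. So we may close up strands of a diagram, evaluating each closed loop by $\tr$. Let
\[
\varrho\colon\C[T]\otimes A_m\longrightarrow C_m
\]
be the homomorphism that sends $x_j$ to $X$ in the $j$th factor, sends $T_l$ to $\tr_{V_+}X^{2l}$, and lets $W_m$ act as in Lemma~\ref{lem:EFM}. It turns the closing of strands into partial traces.

For $0\le h\le p$, we call $g\in\C[T]\otimes\C[x_1^2,\dots,x_h^2]^{S_h}$ a \emph{$p$-relation} if it vanishes under the substitution $T_l\mapsto x_1^{2l}+\dots+x_p^{2l}$. We define $q$-relations in the same way. The next lemma is a form of the fundamental theorems of Razmyslov \cite{Raz74} and Procesi \cite{Pro76}.

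\begin{lemma}\label{lem:SFT}
The map $\varrho$ is surjective. Its kernel lies in the ideal generated by $\sa^+_{p+1}$ and $\sa^-_{q+1}$, the elements $g\sa_h^+$ for $p$-relations $g$, and the elements $g\sa^-_h$ for $q$-relations $g$, where $h\le m$.
\end{lemma}

\begin{proof}
Fix a degree $l$. For $w\in\C W_{m+l}$, let $\epsilon(w)$ be obtained by closing the last $l$ strands of $w\,x_{m+1}\cdots x_{m+l}$. Cutting a diagram open at each of its dots shows that $\epsilon$ maps onto the degree $l$ part of $\C[T]\otimes A_m$.

The element $\epsilon(w)$ is unchanged if $w$ is conjugated by a permutation of the last $l$ strands. It changes sign if $w$ is conjugated by $\gamma_j$ with $j>m$. By averaging, we may assume that $w$ itself has these symmetries. Then $w$ acts on $V^{\otimes(m+l)}$ by an element of $(\End(V^{\otimes m})\otimes S^l\fp)^K$, and $\varrho\epsilon(w)$ is this element regarded as a polynomial map. By \eqref{eq:SW}, $\varrho$ is surjective, and its kernel in degree $l$ is spanned by the elements $\epsilon(w_1\sa^+_{p+1}w_2)$ and $\epsilon(w_1\sa^-_{q+1}w_2)$ with $w_1,w_2\in W_{m+l}$.

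Consider the first kind, drawing $\sa^+_{p+1}$ as a box. Some strands leave the box and return to it. The other $h$ outputs and $h$ inputs of the box are joined to the boundary. So the element lies in the ideal generated by some $Z\in\C[T]\otimes A_h$, where $Z$ is obtained by closing $p+1-h$ strands of $\sa^+_{p+1}$ after decorating them by elements of $1_+A_11_+=\C[x^2]1_+$.

If $h=p+1$, then $Z=\sa^+_{p+1}$. Otherwise, since $Z=\sa^+_hZ\sa^+_h$, we have $Z=g\sa^+_h$ with $g$ symmetric in $x_1^2,\dots,x_h^2$. As $\bigwedge^{p+1}V_+=0$, the element $Z$ acts by zero on $V_+^{\otimes h}$ when $x^2$ is replaced by an arbitrary $\theta\in\End(V_+)$ and $T_l$ by $\tr\theta^l$. Take $\theta$ diagonal and apply $Z$ to the wedge product of the first $h$ basis vectors. This shows that $g$ is a $p$-relation. The second kind is treated in the same way.
\end{proof}

\subsection{Proof of Theorem \ref{thm:corner}}
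Put $m=d-n$. Since $\bigwedge^nV$ is a line, $\sa_nC_d\sa_n=C_m$. We have maps
\begin{equation}\label{eq:gr}
\sa_n\overline A_d\sa_n\twoheadrightarrow\operatorname{gr}(\sa_n\overline\HH\sa_n)\longrightarrow C_m,
\end{equation}
and it suffices to prove that the composite is bijective.

\emph{Step 1: traces.} For $u\in A_1$, let $u_{(j)}$ denote $u$ on the $j$th strand, and put $\Tr u=\sa_n\sum_{j\le n}u_{(j)}\in\sa_n\overline A_d\sa_n$. The map $\Tr$ is a homomorphism of Lie algebras. By \eqref{eq:SW}, $\Tr1_+=p\,\sa_n$ and $\Tr1_-=q\,\sa_n$.

For $u$ of odd degree we get $2\Tr u=[\Tr\gamma,\Tr(\gamma u)]=0$. Hence
\[
\Tr(x^{2l}1_+)-\Tr(x^{2l}1_-)=[\Tr(1_+x),\Tr(x^{2l-1}1_+)]=0\qquad(l\geq1).
\]
Elements of even degree in $A_1$ commute. So there is a homomorphism
\[
\Psi\colon\C[T]\otimes A_m\longrightarrow\sa_n\overline A_d\sa_n
\]
that sends $\tr u$ to $\Tr u$ and places $A_m$ on the last $m$ strands. Its composite with \eqref{eq:gr} is $\varrho$. By Lemma~\ref{lem:SFT}, it remains to show that $\Psi$ is surjective and kills $\ker\varrho$.

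\emph{Step 2: $\Psi$ is surjective.} Decorations on the last $m$ strands commute with $\sa_n$. So it is enough to treat $Y=\sa_nuw\sa_n$, where $w\in S_d$ and $u=u_1\otimes\dots\otimes u_n$ lies on the first $n$ strands. We use induction on the number of decorated positions, that is, of $j$ with $u_j\neq1$.

If there are none, then $Y$ acts on $\bigwedge^nV\otimes V^{\otimes m}$ by a $GL(V)$-endomorphism. By Schur--Weyl duality and \eqref{eq:SW}, it lies in $\Psi(\C S_m)$.

Let $I=\{j\le n: w^{-1}(j)\le n\}$. A decoration at a position $j\le n$ outside $I$ slides through $w$ to one of the last $m$ strands, and can be factored out on the right. We may therefore assume that all decorated positions lie in $I$. Permuting the decorations within $I$ does not change $Y$, because the two antisymmetrizers contribute the same sign.

Choose a decorated position $j_0$, put $v=u_{j_0}$, and write $u=v_{(j_0)}u'$. Then
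\[
\Tr(v)\cdot\sa_nu'w\sa_n=\sum_{j\le n}\sa_nv_{(j)}u'w\sa_n .
\]
By induction, the image of $\Psi$ contains the left side, the terms with $j\notin I$, and the terms where $j$ is decorated in $u'$. Every other term equals $Y$, and $j=j_0$ is such a term. Hence $Y$ lies in the image.

\emph{Step 3: $\Psi$ kills the relations.} It kills $\sa^+_{p+1}$ and $\sa^-_{q+1}$ by definition. Let $g$ be a $p$-relation on $h$ strands. By \eqref{eq:SW}, $\sa_n$ is a scalar multiple of $\sa_n(\sa_q^-\otimes\sa_p^+)\sa_n$. So $\Psi(g\sa^+_h)=0$ will follow from
\[
\tilde g\,e=0\ \text{ in }\overline A_{p+h},\qquad e=\sa^+_p\otimes\sa^+_h .
\]
Here $\tilde g$ is obtained from $g$ by placing its $h$ variables on the last $h$ strands and substituting $T_l\mapsto x_1^{2l}+\dots+x_p^{2l}$.

Let $w$ exchange $j$ and $p+j$ for $1\le j\le h$. The $GL(V_+)$-module $\bigwedge^pV_+\otimes\bigwedge^hV_+$ is irreducible. Evaluating on a highest weight vector and using \eqref{eq:SW} gives $ewe=\binom ph^{-1}e$.

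Write $\tilde g=\sum g'g''$, where $g'$ is symmetric in $x_1^2,\dots,x_p^2$ and $g''$ is symmetric in $x_{p+1}^2,\dots,x_{p+h}^2$. These factors commute with $e$, so
\[
\tbinom ph^{-1}\tilde g\,e=\sum g''\,ewe\,g'=e\Bigl(\sum g''\,(g')^w\Bigr)we .
\]
The sum in parentheses is $g$ with $T_l$ replaced by the power sum in $p$ variables that include its own $h$ variables. It vanishes because $g$ is a $p$-relation. The argument for $q$-relations is the same, using $\Tr(x^{2l}1_-)$ in place of $\Tr(x^{2l}1_+)$. \qed

\section{Harish-Chandra modules and one-sided oKLRW algebras}
In this section, we prove Theorem~\ref{thm:main}. We return to the notation \eqref{eq:z}--\eqref{eq:F}.

\subsection{The Langlands classification}
Consider the involutions $w\in S_n$ such that $z_i+z_{w(i)}\in\Z$ for all $i$, and $z_i\in\frac12+\Z$ whenever $w(i)=i$. Let $\Par(z)$ be the set of resulting multisegments
\[
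\phi=\sum_{i=1}^n[z_i,-z_{w(i)}].
\]
They correspond bijectively to the Langlands parameters of real unitary groups with infinitesimal character $\Lambda$. The parameter of $\phi$ restricts to $\C^\times$ as $\zeta\mapsto\bigoplus_i\zeta^{\Lambda_i}\bar\zeta^{-\Lambda_{w(i)}}$; cf.~\cite{BT,DHXZ26} for this type of correspondence. We use the following standard facts \cite{Lan89,Vog93}; see \cite[Sect.~2]{Ato20} for the case of $U(p,q)$.
\begin{itemize}
\item[(L1)] The irreducible objects of $\bigoplus_{p+q=n}\HC_\Lambda(p,q)$ are partitioned into packets $\Pi_\phi$, $\phi\in\Par(z)$, with $|\Pi_\phi|=2^{m(\phi)}$.
\item[(L2)] Let $[z_i,-z_j]\in\phi$ have $\Re(z_i-z_j)$ positive and maximal. Let $\phi'$ be obtained by removing $[z_i,-z_j]$ and $[z_j,-z_i]$. Then each $L\in\Pi_\phi$ embeds in the module induced from $\zeta^{\Lambda_j}\bar\zeta^{-\Lambda_i}\boxtimes L'$, for some $L'\in\Pi_{\phi'}$. The induction is normalized, from the stabilizer of an isotropic line. Its Levi factor is $\C^\times\times U(p-1,q-1)$, where $\zeta\in\C^\times$ scales the line.
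\end{itemize}
In (L2) the smaller group is used with $N+1$ in place of $N$. This leaves $c$, the exponents in $\xi$ and the remaining $z$'s unchanged.

Our standing assumption says that $\Par(z)\neq\emptyset$. Hence there is a graded symplectic space $\bV$ of dimension $2D$ with $\ch\bV=\sum_i\langle z_i\rangle$. We apply Section~\ref{sec:simple} to it, so that $\beta=\beta_k$.

\begin{lemma}\label{lem:count}
Every simple object of $\cS_k$ has the form $S(\IC(\cO_\phi,\mathcal L))$ with $\phi\in\Par(z)$. Hence
\[
\sum_{k\geq0}|\operatorname{Irr}\cS_k|\le\sum_{p+q=n}|\operatorname{Irr}\HC_\Lambda(p,q)|.
\]
\end{lemma}

\begin{proof}
The elements $\langle a\rangle$ with $\Re a\le0$ are linearly independent. So by Proposition~\ref{prop:admissible} and \eqref{eq:starts}, the segments of $\phi$ begin at $z_1,\dots,z_n$. The symmetry and parity conditions on $\phi$ then say that $\phi\in\Par(z)$. Each simple perverse sheaf belongs to only one $k$. Thus the left side is at most $\sum_{\phi\in\Par(z)}2^{m(\phi)}$, which equals the right side by (L1).
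\end{proof}

\subsection{Weights and lowest $K$-types}
Write $F_r$ for the functor \eqref{eq:F} with $r$ copies of $V$.

\begin{lemma}\label{lem:weights}
Let $M\in\HC_\Lambda(p,q)$. Then $F_r(M)=0$ for $r\neq d$, and $F(M)\in\cS_k$.
\end{lemma}

\begin{proof}
The space $F_r(M)$ is finite-dimensional by admissibility. The generalized infinitesimal characters of $M\otimes V$ are obtained by adding $1$ to one coordinate $\Lambda_j$. Comparing Casimir eigenvalues shows that $\Omega$ has generalized eigenvalue $\Lambda_j-\frac{n-1}2$ on the corresponding summand, so $x_1$ has generalized eigenvalue $z_j$. In particular, every weight $\bi$ of $F_r(M)$ has $\Re i_1<0$.

Iterate this, using $\langle a\rangle-\langle a+1\rangle=t^a+t^{-a}$. We obtain
\[
\sum_{j=1}^r(t^{i_j}+t^{-i_j})=\sum_i\langle z_i\rangle-\sum_i\langle z_i'\rangle,
\]
where $(z_i'+N+\frac n2)_i$ is the infinitesimal character of an irreducible module containing the $K$-type $\xi$.

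By the subquotient theorem and Frobenius reciprocity, that module occurs in a minimal principal series induced from the restriction of $\xi$ to $U(1)^{\min(p,q)}\times U(|p-q|)$. Each $U(1)$ acts with weight $n+2N+1$, so it contributes two coordinates of $z'$ with sum $1$. The last factor contributes $-\frac12,-\frac32,\dots,\frac12-k$, together with $\frac12$ if $p<q$. Since $\langle a\rangle+\langle1-a\rangle=0$, we obtain \eqref{eq:beta}. Counting terms gives $r=d$.
\end{proof}

Let $\mu=(\mu^+\,|\,\mu^-)$ be the highest weight of a $K$-type, and let $\rho_c$ be the half sum of the positive roots of $K$. Arrange the coordinates of $\mu+2\rho_c$ in decreasing order and subtract $\rho$. Let $\lambda(\mu)$ be the nearest point to the result in the cone of weakly decreasing vectors. We use the following theorem of Vogan \cite{Vog79}, in the formulation of \cite{SV98}.
\begin{itemize}
\item[(V1)] If $\mu$ is a lowest $K$-type of an irreducible module with infinitesimal character $\Lambda$, then $\lambda(\mu)$ lies in the convex hull of $S_n\cdot\Re\Lambda$.
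\end{itemize}

\begin{lemma}\label{lem:visible}
Let $L\in\HC_\Lambda(p,q)$ be irreducible. If $\mu$ is a $K$-type of $L$ with $\lambda(\mu)_1<N+\frac n2-1$, then $d\geq n$ and
\[
\Hom_K\bigl(\xi,\mu\otimes{\textstyle\bigwedge^n}V\otimes V^{\otimes(d-n)}\bigr)\neq0 .
\]
In particular, $\sa_nF(L)\neq0$.
\end{lemma}

\begin{proof}
The cone contains $(1,0,\dots,0)$, so projecting to it does not decrease the first coordinate. Hence
\[
\mu_1^++p-1-\tfrac{n-1}2\le\lambda(\mu)_1<N+\tfrac n2-1,
\]
which gives $\mu^+_1\le q+N-1$. Similarly $\mu_1^-\le p+N-1$. Thus $\xi\otimes(\det V)^{-1}\otimes\mu^*$ is a polynomial representation of $K$, and it occurs in $V^{\otimes r}$ for some $r\geq0$. Then $\sa_nF_{n+r}(L)\neq0$, so $n+r=d$ by Lemma~\ref{lem:weights}. By (V1) and \eqref{eq:z}, the hypothesis holds for a lowest $K$-type of $L$.
\end{proof}

\subsection{An equivalence relating $\HC_\Lambda(p,q)$ and $\overline{\cR}{}^c_\beta$}

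\begin{theorem}\label{thm:equiv}
The functor $F\colon\HC_\Lambda(p,q)\to\cS_k$ is an equivalence. Hence $\HC_\Lambda(p,q)\cong\overline{\cR}{}^c_\beta\nil$. As $(p,q)$ varies, the modules $F(L)$ with $L$ irreducible are exactly the modules $S(\IC(\cO_\phi,\mathcal L))$ with $\phi\in\Par(z)$.
\end{theorem}

\begin{proof}
Suppose first that $\HC_\Lambda(p,q)\neq0$, so that $d\geq n$. The functor $\sa_nF$ is represented by a finitely generated projective $(\fg,K)$-module $P$, and its endomorphism algebra is $\mathsf B=\sa_nB\sa_n$. By Lemma~\ref{lem:visible}, it kills no irreducible $L\in\HC_\Lambda(p,q)$. Hence the $\sa_nF(L)$ are pairwise non-isomorphic simple $\mathsf B$-modules. Let $\mathcal B$ be the category of finite-dimensional $\mathsf B$-modules whose composition factors are among these.

We claim that $\sa_nF\colon\HC_\Lambda(p,q)\to\mathcal B$ is an equivalence. For $E\in\mathcal B$, the module $P\otimes_{\mathsf B}E$ is finitely generated. The centre of $U(\fg)$ acts on it through its action on $E$, hence with generalized character $\Lambda$. So it lies in $\HC_\Lambda(p,q)$, and $\sa_nF$ sends it to $E$. For $M\in\HC_\Lambda(p,q)$, the kernel and cokernel of $P\otimes_{\mathsf B}\sa_nF(M)\to M$ are killed by $\sa_nF$, so they vanish. This proves the claim.

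By Theorem~\ref{thm:corner}, $\mathsf B=\sa_n\overline\HH\sa_n$. Hence $F(L)$ has exactly one composition factor $S_L$ not killed by $\sa_n$, and $\sa_nS_L\cong\sa_nF(L)$. By Lemma~\ref{lem:weights}, $L\mapsto S_L$ is an injection
\[
\operatorname{Irr}\HC_\Lambda(p,q)\hookrightarrow\operatorname{Irr}\cS_k .
\]
Such an injection exists trivially when $\HC_\Lambda(p,q)=0$. Different signatures have different $k$. So Lemma~\ref{lem:count} forces all these injections to be bijections, and every $S(\IC(\cO_\phi,\mathcal L))$ with $\phi\in\Par(z)$ to be some $S_L$. In particular, $\cS_k=0$ if $\HC_\Lambda(p,q)=0$.

It follows that every simple object of $\cS_k$ is killed by $\sa^+_{p+1}$ and $\sa^-_{q+1}$, and none is killed by $\sa_n$. These elements are idempotents. Hence every object of $\cS_k$ is an $\overline\HH$-module, and $E\mapsto\sa_nE$ is a functor $\cS_k\to\mathcal B$.

This functor is fully faithful. Indeed, for $E,E'\in\cS_k$, let $A$ be the image of $\overline\HH$ in $\End(E\oplus E')$. No simple $A$-module is killed by $\sa_n$. So $A\sa_nA=A$, and $A$ is Morita equivalent to $\sa_nA\sa_n$, which is a quotient of $\mathsf B$.

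The composite of this fully faithful functor with $F$ is an equivalence. Therefore $F$ is an equivalence and $F(L)=S_L$. The statement about $\overline{\cR}{}^c_\beta$ follows from Proposition~\ref{prop:KLR}.
\end{proof}

\begin{example}
Let $(p,q)=(0,1)$ and $z_1=-\frac32$. Then $c=\frac12$, $d=2$, and $\beta$ is the orbit of $(\frac32,\frac12)$. Using the relations $\psi_j^2e(\bi)=e(\bi)$, we find that only $e(-\frac32,-\frac12)$ can survive in $\overline{\cR}{}^c_\beta$. On this idempotent, $y_2-y_1=\psi_1^2=0$ and $-y_2=\psi_2^2=0$. So $\overline{\cR}{}^c_\beta=\C$, as it should be for a compact group.
\end{example}

\subsection{Langlands parameters}
We first locate a weight of $F(L)$. The computation is of the kind carried out for principal series in \cite{AS98,Ma,CT11}.

\begin{lemma}\label{lem:jacquet}
In the situation of (L2), let $F'$ be the functor for $U(p-1,q-1)$ and $N+1$. If $\bi'$ is a weight of $F'(L')$, then $(z_i,z_i+1,\dots,-z_j,\bi')$ is a weight of $F(L)$.
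\end{lemma}

\begin{proof}
Choose unit vectors $v_\pm\in V_\pm$, and put $u=v_++v_-$ and $u'=v_+-v_-=Ju$. Let $V_1$ be their span and $V_0$ its orthogonal complement. We use matrix units for the basis consisting of $u$, $u'$ and a basis of $J$-eigenvectors $a$ of $V_0$. The nilradical $\mathfrak n$ of the stabilizer of $\C u'$ is spanned by the $E_{u'a}$, the $E_{au}$ and $E_{u'u}$.

Let $\ell\colon L\to L'$ be evaluation at the identity. For $r\geq0$, put
\[
\ell_r=\ell\otimes(u^*)^{\otimes r}\colon L\otimes V^{\otimes r}\to L' .
\]
This map commutes with $\mathfrak{gl}(V_0)$ and satisfies
\begin{equation}\label{eq:ell}
\ell_r\,\mathfrak n=0,\qquad\ell_rE_{uu}=\bigl(\Lambda_i-\tfrac{n-1}2+r\bigr)\ell_r .
\end{equation}

By Frobenius reciprocity, $\ell\otimes1$ is injective on $F(L)$. Compare weights for the circle acting on $V_1$ by scalars. This shows that the image lies in the sum of those tensor products in which exactly
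\[
l=n+2N+1-\Lambda_i-\Lambda_j=1-z_i-z_j
\]
factors are $V_1$ and the others are $V_0$. Let $\operatorname{pr}\colon V\to V_0$ be the projection, and set
\[
\pi=\ell_l\otimes\operatorname{pr}^{\otimes(d-l)} .
\]
It maps $F(L)$ to $F'(L')$. It is nonzero on $F(L)$, because $W_d$ permutes the factors and exchanges $u$ with $u'$ in any factor.

By \eqref{eq:ell}, $\pi x_r=(z_i+r-1)\pi$ for $r\le l$. Clearly $\pi$ intertwines $s_{l+1},\dots,s_d$ with the simple reflections acting on $F'(L')$. If $d>l$, we check that it also intertwines $x_{l+1}$ with the first variable.

Put $M=L\otimes V^{\otimes l}$, take $v\in F(L)$, and expand $\pi\Omega_{M,l+1}v$. By \eqref{eq:ell}, only two kinds of terms remain. Those from $\mathfrak{gl}(V_0)$ give the Casimir tensor of $\mathfrak{gl}(V_0)$ applied to $\pi v$. The others are $\pi E_{ua}^ME_{au}^{(l+1)}v$. In these we may replace $E_{ua}$ by $Z_a=E_{ua}+JE_{ua}J\in\fk$, since $JE_{ua}J=\pm E_{u'a}\in\mathfrak n$. As $\xi(Z_a)=0$, we have $Z_a^Mv=-\sum_{r>l}Z_a^{(r)}v$. Only $r=l+1$ survives under $\pi$, and $E_{au}Z_a=E_{aa}$. So these terms add up to $-\pi v$, which accounts for the change from $N$ to $N+1$.

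By \eqref{eq:hecke}, $\pi$ is therefore a homomorphism of $\HH_{d-l}(c)$-modules. Its target is simple by Theorem~\ref{thm:equiv}, or is $\C$ if $n=2$. Hence $\pi$ is surjective, and the lemma follows.
\end{proof}

\begin{theorem}\label{thm:param}
For $\phi\in\Par(z)$, the map $L\mapsto F(L)$ is a bijection from $\Pi_\phi$ onto the set of modules $S(\IC(\cO_\phi,\mathcal L))$.
\end{theorem}

\begin{proof}
Let $\Delta_s,\dots,\Delta_1$ be the segments of $\phi$ whose midpoints have positive real part, listed so that these real parts weakly decrease. Let $L\in\Pi_\phi$ and write $F(L)=S(\cF)$. By Lemma~\ref{lem:jacquet} and induction, $F(L)$ has a weight $\bi$ beginning with $\Delta_s\cdots\Delta_1$. So $\cF$ occurs in $\cK_\bi$.

Take $y\in\cO_\phi$ and write $\bV=\bigoplus_{r=-s}^sM_r$, where $M_r$ is a block of type $\Delta_r$ for $r>0$. The midpoints of the segments of $M_0$ have real part $0$. If one segment lies below another, its midpoint has strictly smaller real part. So Lemma~\ref{lem:ext} gives $[y,\fr_0]=\fr_{-1}$, and hence $\fr_{-1}\subset\overline{\cO_\phi}$.

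Graded isotropic flags with the same graded dimensions are conjugate under $\bG$. Therefore $\cK_\bi$, and with it $\cF$, is supported on $\bG\cdot\fr_{-1}\subset\overline{\cO_\phi}$.

We finish by induction on $\dim\cO_\phi$. By Theorem~\ref{thm:equiv}, the map $L\mapsto\cF$ is injective, and the orbit of $\cF$ belongs to $\Par(z)$. By induction, all the sheaves attached to such orbits of smaller dimension come from other packets. So $\Pi_\phi$ maps into the set of sheaves $\IC(\cO_\phi,\mathcal L)$. Both sets have $2^{m(\phi)}$ elements.
\end{proof}

\subsection{Unitarity and $p$-adic groups}
By \cite[Thm.~1.5]{Vog84}, the positive and negative parts of the signature of an irreducible Hermitian module are finite integer combinations of $K$-characters of tempered modules, whose lowest $K$-types $\mu$ satisfy $\|\lambda(\mu)\|\le\|\Re\Lambda\|$. Taking a minimal term in the negative part gives the following.
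\begin{itemize}
\item[(V2)] If a nonzero invariant Hermitian form on an irreducible module with infinitesimal character $\Lambda$ is not positive definite, then it takes a negative value on a $K$-type $\mu$ with $\|\lambda(\mu)\|\le\|\Re\Lambda\|$.
\end{itemize}

\begin{theorem}\label{thm:unitary}
Assume $N+\frac n2>1+\|\Re\Lambda\|$. An irreducible $L\in\HC_\Lambda(p,q)$ is unitary if and only if $F(L)$ is unitary.
\end{theorem}

\begin{proof}
Following \cite{CT11}, give $V$ the positive definite form for which $J$ and the real points of $\fp$ are self-adjoint. Let $L^h$ be the Hermitian dual of $L$. Its pairing with $L$ induces a nondegenerate pairing of $F(L^h)$ with $F(L)$, which is $W_d$-invariant. We have $\Omega^\fp=\sum Y_r\otimes Y_r$ for an orthonormal basis $(Y_r)$ of the real points of $\fp$. These elements are skew-adjoint for the pairing of $L^h$ with $L$. So $\tilde x$ is skew-adjoint by Lemma~\ref{lem:EFM}. Hence $F(L^h)\cong F(L)^h$, and $F(L)$ is unitary if $L$ is.

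Conversely, suppose that $F(L)$ is unitary. Then $F(L^h)\cong F(L)$. The module $L^h$ has infinitesimal character $\overline\Lambda$. Comparing weights by Lemma~\ref{lem:weights} gives $\sum_i\langle\bar z_i\rangle=\sum_i\langle z_i\rangle$, so $\overline\Lambda=\Lambda$ in $\C^n/S_n$. Thus $L^h\cong L$ by Theorem~\ref{thm:equiv}, and $L$ carries a nondegenerate invariant Hermitian form.

Since $F(L)$ is simple, the induced form on it is definite, and we may assume that it is positive. The decomposition
\[
F(L)=\bigoplus_\mu\Hom_K(\mu,L)\otimes\Hom_K(\xi,\mu\otimes V^{\otimes d})
\]
is orthogonal, and the second factors are positive definite. By Lemma~\ref{lem:visible}, the second factor is nonzero for every $K$-type $\mu$ of $L$ with $\|\lambda(\mu)\|\le\|\Re\Lambda\|$. So the form on $L$ is positive on all these $K$-types. By (V2), $L$ is unitary.
\end{proof}

Finally, suppose that $\Lambda$ is real. Let $\mathbb F$ be a $p$-adic field with residue field of order $q_{\mathbb F}$, and let $\sigma\in Sp(\bV)$ act on $\bV_j$ by $q_{\mathbb F}^{\,j}$. The pairs $(\sigma,y)$ with $y\in\bE$ are unramified Langlands parameters for the split and non-split forms of $SO_{2D+1}(\mathbb F)$.

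Let $\mathcal U_\sigma$ be the direct sum, over these two groups, of the categories of finite length smooth representations whose composition factors are unipotent and have such a parameter. By \cite{Lus95c} (see also \cite[Thm.~E]{Sol}), $\mathcal U_\sigma$ is the direct sum over $k$ of the categories of finite-dimensional modules with weights in $\beta_k$ over the graded Hecke algebras of Theorem~\ref{thm:lusztig}. Under this equivalence, $S(\IC(\cO,\mathcal L))$ has parameter $(\sigma,y)$ with $y\in\cO$. By \cite{BM93,BC13}, it preserves and reflects the unitarity of irreducible objects.

\begin{corollary}\label{cor:padic}
Let $\Lambda$ be real and $N+\frac n2>1+\|\Lambda\|$. Then $\bigoplus_{p+q=n}\HC_\Lambda(p,q)$ is equivalent to the Serre subcategory of $\mathcal U_\sigma$ generated by the irreducible representations whose parameter $y$ has exactly $n$ Jordan blocks. The equivalence maps $\Pi_\phi$ onto the packet of $\cO_\phi$, and it matches the unitary irreducible representations on the two sides.
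\end{corollary}

\begin{proof}
Multiply \eqref{eq:starts} by $1-t$ and compare the coefficients of the $t^{z_i}$. This shows that the beginnings of the segments of any orbit include $z_1,\dots,z_n$, with multiplicities. So $\Par(z)$ is the set of orbits with exactly $n$ Jordan blocks. Now combine Theorems \ref{thm:equiv}, \ref{thm:param} and \ref{thm:unitary}.
\end{proof}

\end{document}
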